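\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\rd}{\,\mathrm d}
\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Uniqueness and symmetry of positive solutions of the Lane--Emden system in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega\subset\R^n$ be a bounded convex domain whose symmetries have only one common fixed point, for instance a centrally symmetric one. We prove that the Lane--Emden system
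$$-\Delta u=v^p,\quad -\Delta v=u^q\quad\text{in }\Omega,\qquad u=v=0\quad\text{on }\pa\Omega,$$
has at most one positive solution for all positive integers $p,q$ with $pq>1$. There is no restriction on the dimension, on the size or ratio of the exponents, or on the regularity of $\pa\Omega$. We also extend the Gidas--Ni--Nirenberg theorem from reflections to arbitrary isometries. For gradient and Hamiltonian systems whose nonlinearities are power series with nonnegative coefficients, every positive solution in a convex domain inherits all symmetries of the domain, and all its critical points are fixed by them. Both proofs represent a solution by a Gibbs measure on a tree.
\end{abstract}

\section{Introduction}

This paper is about the number and the shape of the solutions of
\begin{equation}\label{LE}
\begin{cases}
-\Delta u=v^p,\quad u>0,&\text{in }\Omega,\\
-\Delta v=u^q,\quad v>0,&\text{in }\Omega,\\
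u=v=0,&\text{on }\pa\Omega,
\end{cases}
\end{equation}
where $\Omega\subset\R^n$, $n\ge2$, is a bounded convex domain. All solutions belong to $C^2(\Omega)\cap C(\overline\Omega)$. If $\Omega$ is smooth, $p,q\ge1$ and $pq>1$, a solution exists exactly when
\begin{equation}\label{sub}
\frac1{p+1}+\frac1{q+1}>1-\frac2n;
\end{equation}
see \cite{CdFM,Mi} and the survey \cite{BST}. Much less is known about uniqueness. It holds when $pq<1$, and in a ball \cite{Tr,Dal}. Chen, Li and Zou \cite{CLZ} proved it by blow-up analysis in smooth convex planar domains, when $p$ and $q$ are large and $|p-q|$ is bounded. Guo and Pu \cite{GP} have since studied large exponents that grow at different rates.

For $p=q$ one has $u=v$, and the question becomes Dancer's conjecture \cite{Dan} that
\begin{equation}\label{scalar}
-\Delta u=u^p,\quad u>0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\pa\Omega,
\end{equation}
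has at most one solution in a convex domain. After the partial results of \cite{Dan,Lin,DGP,DGIP}, the planar case was recently settled in \cite{CLPZZ} and \cite{BCDT}. These two proofs rest on a Cauchy--Riemann inequality for a difference of Hessians, a tool tied to one equation in two variables. For $n\ge3$ there are results for domains near a ball and for exponents near the ends of the subcritical range \cite{Zou,Lin,Gr}.

We give an argument that uses neither planar topology nor an asymptotic regime.

\subsection{Uniqueness}

A \emph{symmetry} of $\Omega$ is an isometry of $\R^n$ that maps $\Omega$ onto itself. We call $\Omega$ \emph{centred} if its symmetries have exactly one common fixed point. Every centrally symmetric domain is centred. So are regular simplices, and planar domains invariant under a nontrivial rotation. A centred domain need not have any hyperplane of symmetry.

\begin{theorem}\label{thm1}
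Let $\Omega\subset\R^n$ be a centred bounded convex domain, and let $p,q$ be positive integers with $pq>1$. Then \eqref{LE} has at most one solution.
\end{theorem}

\begin{corollary}
If in addition $\Omega$ is smooth and \eqref{sub} holds, then \eqref{LE} has exactly one solution.
\end{corollary}

In the plane this covers all integer pairs with $pq>1$. In $\R^3$, with $p\le q$, it covers $p=1$ and $p=2$ with any $q\ge2$, $p=3$ with $q\le10$, and $p=4$ with $q\le6$. The case $p=1$ is the Navier problem $\Delta^2u=u^q$, $u=\Delta u=0$ on $\pa\Omega$.

Theorem \ref{thm1} does not settle the whole uniqueness problem for \eqref{LE}. The proof needs both the integrality of the exponents and the centre. We also make no claim about nondegeneracy.

\subsection{Symmetry}

The method of moving planes \cite{GNN,Tr} shows that solutions inherit the reflection symmetries of a convex domain. It does not reach the map $x\mapsto-x$, or a rotation of finite order, unless that map is a product of reflection symmetries. The first half of our argument treats all symmetries at once. It needs no centre, and it applies to the systems
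\begin{equation}\label{gen}
\begin{cases}
-\Delta u_i=\pa_iF(v),\quad u_i>0,&\text{in }\Omega,\\
-\Delta v_i=\pa_iG(u),\quad v_i>0,&\text{in }\Omega,\\
u_i=v_i=0,&\text{on }\pa\Omega,
\end{cases}\qquad i=1,\dots,\ell .
\end{equation}

\begin{theorem}\label{thm2}
Let $\Omega\subset\R^n$ be any bounded convex domain. Let $(u,v)$ solve \eqref{gen}, where $F$ and $G$ are power series in $\ell$ variables with nonnegative coefficients, convergent in neighbourhoods of $v(\overline\Omega)$ and $u(\overline\Omega)$ respectively. Let $w$ be any of the functions $u_i,v_i$. Then:
\begin{itemize}
\item[(a)] $w\circ\gamma=w$ for every symmetry $\gamma$ of $\Omega$;
\item[(b)] if $\pi$ is the orthogonal projection onto the common fixed set of a group of symmetries of $\Omega$, then
$$(x-\pi x)\cdot\nabla w(x)<0\qquad\text{for all }x\in\Omega\text{ with }x\neq\pi x.$$
\end{itemize}
In particular, if $\Omega$ is centred, the centre is the only critical point of $w$.
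\end{theorem}

The choice $F=G$, $v=u$ gives the gradient systems $-\Delta u=\nabla F(u)$. These include the equations $-\Delta u=\lambda e^u$ and $-\Delta u=\lambda(1-u)^{-2}$ (with $u<1$), and $-\Delta u=\lambda u+u^p$ with $\lambda\ge0$ and $p$ a positive integer. No stability or growth condition is imposed. The Hamiltonian system $-\Delta u_1=\pa_2H(u)$, $-\Delta u_2=\pa_1H(u)$ is obtained from $v=(u_2,u_1)$, $G=H$ and $F(v_1,v_2)=H(v_2,v_1)$.

\medskip
We now describe the method. Write the Green function as the time integral of the Dirichlet heat kernel $k_t$, and iterate \eqref{LE}. Since $p$ and $q$ are integers, this produces a probability measure on a tree with degrees $q+1$ and $p+1$. Each vertex carries a point of $\Omega$, and each edge carries a time $t$ and the weight $k_t$. This is the classical passage from fixed points to Markov chains on trees \cite{Za}. The measure is not log-concave, but it has two separate convexity properties.

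First, when the times are fixed, the interaction between the points is convex by a theorem of Brascamp and Lieb \cite{BL}. It follows that the law of the times determines the law of the points, and this gives Theorem \ref{thm2}.

Second, when the points are integrated out in a centred domain, the interaction between the \emph{logarithms} of the times is convex. This comes from the inequality behind the (B)-theorem of Cordero-Erausquelin, Fradelizi and Maurey \cite{CFM}. It follows that all solutions have the same law of times, and this gives Theorem \ref{thm1}.

In both steps we pass from convexity to uniqueness by driving two configurations with the same noise. That idea is due to Funaki and Spohn \cite{FS}, for gradient fields on $\mathbb Z^d$. We replace their infinite-dimensional dynamics by a minimization over stationary couplings.

Section 2 collects two tools. In Section 3 we construct the tree of a solution and prove Theorem \ref{thm2}. Section 4 contains the second convexity property and some uniform estimates on finite graphs. Theorem \ref{thm1} is proved in Section 5.

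We use the following notation.
\begin{itemize}
\item $C$ and $c$ are positive constants, and $\lambda_1$ is the first Dirichlet eigenvalue of $\Omega$.
\item Points of $\Omega^2=\Omega\times\Omega$ are written $z=(x,y)$. For functions of $z$, $\nabla$ is the full gradient.
\item $C_b^3$ is the space of functions whose derivatives of order $0,\dots,3$ are bounded and continuous.
\end{itemize}

\section{Preliminary}

\subsection{The heat kernel}

Let $k_t(x,y)$ be the kernel of $e^{t\Delta}$ in $\Omega$ with the Dirichlet condition. It is smooth and positive on $(0,\infty)\times\Omega^2$. Put
$$g_t(x,y)=(4\pi t)^{-n/2}e^{-|x-y|^2/4t},\qquad W_t=-\log k_t,\qquad J(\sigma,z)=\pa_\sigma\log k_{e^\sigma}(z).$$
If $-\Delta w=h$ is bounded and $w=0$ on $\pa\Omega$, then
\begin{equation}\label{green}
w(x)=\int_0^\infty\!\!\int_\Omega k_t(x,y)h(y)\rd y\rd t .
\end{equation}

\begin{lemma}\label{heat}
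\begin{itemize}
\item[(a)] We have $k_t\le g_t$ and $|\pa_tk_t|\le Ct^{-1-n/2}$ for all $t$, and $k_t\le Ce^{-\lambda_1t}$ for $t\ge1$. On each compact subset of $\Omega^2$, $k_t\ge c\,g_t$ for $t\le1$ and $k_t\ge c\,e^{-\lambda_1t}$ for $t\ge1$.
\item[(b)] For each $t$, $k_t$ tends to $0$ at $\pa(\Omega^2)$, and $W_t$ is strictly convex on $\Omega^2$.
\item[(c)] $\displaystyle\int_0^\infty\!\!\int_{\Omega^2}\big(|\nabla k_t|+t|\pa_tk_t|\big)\rd z\rd t<\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
With $B$ a standard Brownian bridge, $k_t=g_tb_t$, where
$$b_t(x,y)=\mathbb P\big\{(1-\tau)x+\tau y+\sqrt{2t}\,B_\tau\in\Omega\ \text{ for all }\tau\in[0,1]\big\}.$$
Since $\Omega$ is convex, $b_t$ is nonincreasing in $t$. This gives $k_t\le g_t$, and $k_t\ge b_1g_t$ for $t\le1$. The other bounds in (a) follow from the eigenfunction expansion.

Comparison with a supporting half-space gives $k_t(z)\le C_t\dist(z,\pa(\Omega^2))$. The function $W_t$ is convex by \cite{BL}. It is real analytic in $z$, because $2\pa_tk=\Delta_zk$. If it were affine on a segment, it would be affine on the whole chord of $\Omega^2$ through that segment. This is impossible, since $W_t\to\infty$ at the boundary. So (b) holds.

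On a line parallel to a coordinate axis, $k_t(\cdot,y)$ is unimodal, so its total variation is twice its maximum. By (a), $\int_\Omega|\nabla_xk_t|\rd x$ is therefore at most $Ct^{-1/2}$, and at most $Ce^{-\lambda_1t}$ for $t\ge1$. The same holds in $y$. Finally, $\pa_tb_t\le0$ gives
$$t|\pa_tk_t|\le 2k_t\Big|\frac{|x-y|^2}{4t}-\frac n2\Big|-t\,\pa_tk_t .$$
The first term is integrable by (a). The second is handled by an integration by parts in $t$.
\end{proof}

\subsection{Two Metropolis steps with the same noise}

Let $X$ be a random vector in $\R^d$. Suppose that, given some $\sigma$-field, $X$ has a continuous conditional density $\varrho\in W^{1,1}(\R^d)$, and that $\beta=\nabla\log\varrho(X)$ satisfies $\E|\beta|<\infty$. Let $Z$ be a standard Gaussian vector and let $U$ be uniform on $[0,1]$, independent of each other and of everything else. For $h>0$ the \emph{Metropolis step} is
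$$X^h=X+hZ\,\mathbf 1_{\{U<\varrho(X+hZ)/\varrho(X)\}}.$$
Since $\min\{\varrho(x),\varrho(x')\}$ is symmetric in $x,x'$, the vector $X^h$ also has conditional density $\varrho$.

Let $\wt X,\wt\varrho,\wt\beta$ be a second such triple on the same probability space, with its own $\sigma$-field. Define $\wt X^h$ with the same $Z$ and $U$.

\begin{lemma}\label{metro}
For $\varphi=\varphi(x,\wt x)\in C_b^3(\R^{2d})$,
$$\lim_{h\to0}\frac2{h^2}\E\big[\varphi(X^h,\wt X^h)-\varphi(X,\wt X)\big]
=\E\Big[\sum_{i=1}^d(\pa_{x_i}+\pa_{\wt x_i})^2\varphi+\beta\cdot\nabla_x\varphi+\wt\beta\cdot\nabla_{\wt x}\varphi\Big],$$
where the derivatives are taken at $(X,\wt X)$.
\end{lemma}

\begin{proof}
Let $r_h=(1-\varrho(X+hZ)/\varrho(X))_+$ be the rejection probability, and define $\wt r_h$ likewise. The quantity
$$\int\big|h^{-1}(\varrho(x+hZ)-\varrho(x))-Z\cdot\nabla\varrho(x)\big|\rd x$$
tends to $0$ and is at most $2|Z|\int|\nabla\varrho|$. Since $\E\int|\nabla\varrho|=\E|\beta|$, dominated convergence gives
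$$\E\Big[(1+|Z|^2)\,\big|h^{-1}r_h-(-Z\cdot\beta)_+\big|\Big]\to0 .$$
Now expand $\varphi$ to second order. The first order term in $x$ has expectation
$$-h\,\E[r_hZ\cdot\nabla_x\varphi]=\tfrac12h^2\,\E[\beta\cdot\nabla_x\varphi]+o(h^2),$$
and similarly in $\wt x$. In the second order term we may treat both steps as accepted, with an error at most $Ch^2\E[(r_h+\wt r_h)|Z|^2]=o(h^2)$. The remainder is $O(h^3)$.
\end{proof}

\section{Random trees and symmetry}

In this section $\Omega$ is any bounded convex domain.

\subsection{The times determine the points}

By a \emph{tree} we mean a locally finite tree, finite or infinite, with the following structure. Each edge $e$ joins a black vertex $e^-$ to a white vertex $e^+$. The edges at each vertex are cyclically ordered. One edge $o$ is the root. Such a tree has no nontrivial automorphism, so its edges and vertices can be named by their position relative to $o$.

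Edges and vertices may carry marks in Polish spaces. Marked trees form a Polish space, in which convergence means convergence of the shape and of the marks within each finite distance of $o$.

Let $\rho_\pm e$ be the edge that follows $e$ at the vertex $e^\pm$. A random marked tree is \emph{stationary} if its law is unchanged when the root is moved to $\rho_-o$, and also when it is moved to $\rho_+o$. If $\psi$ is a function of the marked tree, let $\psi_e$ be its value when the root is moved to $e$. Splitting according to the degree of $o^\pm$, we obtain for a stationary tree
\begin{equation}\label{mtp}
\E\Big[\frac1{\deg o^\pm}\sum_{e\ni o^\pm}\psi_e\Big]=\E\,\psi_o
\end{equation}
whenever $\psi$ is nonnegative or integrable. Also, a property that holds almost surely at $o$ holds almost surely at every edge.

An \emph{environment} $\omega$ is a random tree whose edges carry times $t_e>0$ and possibly further marks. A \emph{configuration} $\mathbf x$ assigns a point $x_a\in\Omega$ to each vertex $a$. We write $z_e=(x_{e^-},x_{e^+})$.

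\begin{definition}\label{adm}
A random pair $(\omega,\mathbf x)$ is \emph{admissible} if:
\begin{itemize}
\item[(i)] it is stationary;
\item[(ii)] for each finite set $\Lambda$ of vertices of one colour, given $\omega$ and the points outside $\Lambda$, the points $x_a$, $a\in\Lambda$, are independent, with densities proportional to $\prod_{b\sim a}k_{t_{ab}}(\cdot,x_b)$;
\item[(iii)] $\E|\nabla W_{t_o}(z_o)|<\infty$.
\end{itemize}
\end{definition}

By (ii), all the black points are independent given $\omega$ and the white points, and vice versa.

\begin{proposition}\label{points}
Two admissible pairs whose environments have the same law have the same law.
\end{proposition}

\begin{proof}
Consider the stationary laws of triples $(\omega,\mathbf x,\wt{\mathbf x})$ for which $(\omega,\mathbf x)$ and $(\omega,\wt{\mathbf x})$ are the two given pairs. One such law is obtained by taking $\mathbf x$ and $\wt{\mathbf x}$ independent given $\omega$. The set of these laws is weakly closed, and it is tight because the marginals are fixed. So we can choose one that minimizes
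$$\E\,\frac{|x_{o^-}-\wt x_{o^-}|^2}{\deg o^-}+\E\,\frac{|x_{o^+}-\wt x_{o^+}|^2}{\deg o^+}.$$

Perform a Metropolis step at every black vertex, in both configurations, with the densities in (ii). Use independent noises at different vertices, and the same noise for $x_a$ and $\wt x_a$. This preserves both marginals. It preserves stationarity, because the rule does not refer to the root. Hence the first term of the cost cannot decrease.

We apply Lemma \ref{metro} at $o^-$, under the probability measure weighted by $1/\deg o^-$, with a function $\varphi$ equal to $|x-\wt x|^2$ on $\Omega^2$. The densities in (ii), extended by zero, are continuous and log-concave, so they lie in $W^{1,1}(\R^n)$. The vector $\beta=-\sum_{e\ni o^-}\nabla_xW_{t_e}(z_e)$ is integrable for the weighted measure, by \eqref{mtp} and (iii). The lemma and \eqref{mtp} give
$$\E\big[(x_{o^-}-\wt x_{o^-})\cdot\big(\nabla_xW_{t_o}(z_o)-\nabla_xW_{t_o}(\wt z_o)\big)\big]\le0 .$$
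Adding the corresponding inequality for the white vertices, we get
$$\E\big[(z_o-\wt z_o)\cdot\big(\nabla W_{t_o}(z_o)-\nabla W_{t_o}(\wt z_o)\big)\big]\le0 .$$
By strict convexity, $z_o=\wt z_o$ almost surely. By stationarity, $\mathbf x=\wt{\mathbf x}$.
\end{proof}

\subsection{The tree of a solution}

Let $(u,v)$ be as in Theorem \ref{thm2}. The functions $\pa_iF(v)$ and $\pa_iG(u)$ are bounded. They are positive in $\Omega$, being nonzero series with nonnegative coefficients. We grow a random tree whose edges carry a time and a label in $\{1,\dots,\ell\}$.

Choose the label $i$, the time $t$ and the two points $(x,y)$ of the root with density
\begin{equation}\label{root}
c_0\,\pa_iG(u(x))\,k_t(x,y)\,\pa_iF(v(y)),
\end{equation}
where $c_0$ is the normalizing constant. Suppose a black vertex at the point $x$ has been reached by an edge with label $i$. It receives $j\ge0$ further edges, with labels $i_1,\dots,i_j$ in this cyclic order, with probability
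$$\frac{\pa_i\pa_{i_1}\cdots\pa_{i_j}G(0)}{j!}\cdot\frac{u_{i_1}(x)\cdots u_{i_j}(x)}{\pa_iG(u(x))}.$$
These numbers add up to one by Taylor's formula. Each new edge, with label $m$ say, independently receives a time $t$ and an endpoint $y$ with density
$$k_t(x,y)\,\pa_mF(v(y))/u_m(x).$$
This is a probability density by \eqref{green}. White vertices are treated in the same way, with $(u,G)$ and $(v,F)$ interchanged. Let $\omega$ be the resulting tree with its labels and times, and let $\mathbf x$ be its points.

\begin{lemma}\label{tree}
The pair $(\omega,\mathbf x)$ is admissible. Given $\omega$ and the points outside any finite set $\Lambda$ of vertices, the points in $\Lambda$ have density proportional to $\prod_ek_{t_e}(z_e)$, the product being over the edges that meet $\Lambda$.
\end{lemma}

\begin{proof}
Stop the construction after finitely many vertices have been treated. The denominators cancel, so the part already built has density
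\begin{equation}\label{density}
c_0\prod_ek_{t_e}(z_e)\prod_a\theta_a .
\end{equation}
For a treated black vertex whose edges have labels $i_0,\dots,i_j$, the factor is $\theta_a=\pa_{i_0}\cdots\pa_{i_j}G(0)/j!$. For an untreated black vertex reached by the label $i$, it is $\theta_a=\pa_iG(u(x_a))$. For white vertices, $F$ and $v$ replace $G$ and $u$.

Formula \eqref{density} does not depend on which edge is the root. Applied to the balls around $o^-$ and around $o^+$, it gives (i). The factors of treated vertices do not depend on the points. So, applied to larger and larger balls containing $\Lambda$, it gives the conditional densities, and in particular (ii). Property (iii) follows from \eqref{root} and Lemma \ref{heat}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It suffices to treat $w=u_i$. We show that $u_i$ is an integral of strictly log-concave functions, each of which has all the symmetries of $\Omega$.

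{\bf Step 1.} Let $\mathcal T_R$ be the $\sigma$-field generated by $\omega$ and the points at distance at least $R\ge1$ from the root edge. Let $\mathcal T=\bigcap_R\mathcal T_R$. By Lemma \ref{tree} and Pr\'ekopa's theorem, the law of $z_o$ given $\mathcal T_R$ has a density $k_{t_o}m_R$, where $m_R$ is log-concave on $\Omega^2$. By the reverse martingale theorem, these laws almost surely converge weakly to the law $\mu$ of $z_o$ given $\mathcal T$.

The $\sigma$-field $\mathcal T$ does not change when the root is moved. Add to each edge $e$ the mark $\mu_e$, and call the enlarged environment $\omega'$. Since $\omega'$ is $\mathcal T$-measurable, the pair $(\omega',\mathbf x)$ is admissible, and $\mu$ is the law of $z_o$ given $\omega'$.

Let $\gamma$ be a symmetry of $\Omega$. As $k_t(\gamma x,\gamma y)=k_t(x,y)$, the pair $(\omega',\gamma\mathbf x)$ is also admissible. By Proposition \ref{points} the two pairs have the same law. Hence $\mu$ is almost surely invariant under $(x,y)\mapsto(\gamma x,\gamma y)$. Using a countable dense set of symmetries, we get this for all $\gamma$ simultaneously.

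{\bf Step 2.} Let $A$ be the event that the root has label $i$ and $t_o\le1$. By \eqref{root}, $\E[\mathbf 1_A/k_{t_o}(z_o)]<\infty$. So $\mu/k_{t_o}$ is almost surely a finite measure on $A$. On this event define
$$w_\tau(\xi)=\int_{\Omega^2}\frac{k_\tau(\xi,y)}{k_{t_o}(x,y)}\rd\mu(x,y),\qquad \tau>0,\ \xi\in\Omega .$$
Then $w_\tau$ is positive and invariant under all symmetries.

If we insert a continuous log-concave cut-off with compact support in $\Omega^2$, the integral becomes a limit of log-concave functions of $\xi$, by Step 1 and Pr\'ekopa's theorem. Letting the cut-off increase to $1$ shows that $w_\tau$ is log-concave. It is also real analytic and tends to zero at $\pa\Omega$, being the heat flow of a finite measure. As in Lemma \ref{heat}(b), it is strictly log-concave.

By \eqref{root} and \eqref{green},
\begin{equation}\label{mix}
\int_0^\infty\E[\mathbf 1_Aw_\tau(\xi)]\rd\tau=c_1u_i(\xi),\qquad c_1=c_0\int_\Omega\pa_iG(u)\rd x>0 .
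\end{equation}
This proves (a).

{\bf Step 3.} Let $x\neq\pi x$. The point $\pi x$ is the average of the orbit of $x$ under the closure of the given group. Hence $w_\tau(x)<w_\tau(\pi x)$. For small $h>0$, log-concavity gives
$$w_\tau\big(x+h(x-\pi x)\big)\le w_\tau(x)\Big(\frac{w_\tau(x)}{w_\tau(\pi x)}\Big)^h.$$
By \eqref{mix} and Fatou's lemma,
$$c_1\,(x-\pi x)\cdot\nabla u_i(x)\le\int_0^\infty\E\Big[\mathbf 1_A\,w_\tau(x)\log\frac{w_\tau(x)}{w_\tau(\pi x)}\Big]\rd\tau<0 .$$
This proves (b).
\end{proof}

\section{Estimates on finite graphs}

From now on $\Omega$ is centred, and its centre is the origin. Its symmetries form a compact group $\Gamma\subset O(n)$, and the average of every $\Gamma$-orbit is $0$. We let $\Gamma$ act diagonally on products of copies of $\Omega$. Then an invariant probability measure has barycentre $0$. An invariant log-concave function is maximal at $0$, and so it is nonincreasing along rays from $0$.

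Let $\G=(V,E)$ be a finite bipartite graph. For $s\in\R^E$ put $t_e=\exp(s_e)$ and
$$\mathcal Z(s)=\int_{\Omega^V}\prod_{e\in E}k_{t_e}(z_e)\rd\mathbf x,\qquad
\rd\nu_s=\frac1{\mathcal Z(s)}\prod_{e\in E}k_{t_e}(z_e)\rd\mathbf x .$$
We also put
$$D_e(s)=\frac{\pa\log\mathcal Z}{\pa s_e}(s)=\int J(s_e,z_e)\rd\nu_s .$$

We need the following inequality of Cordero-Erausquelin, Fradelizi and Maurey. We recall their argument to show that central symmetry plays no role in it.

\begin{lemma}[\cite{CFM}]\label{cfm}
Let $\nu$ be the standard Gaussian measure conditioned on a bounded open convex set. If $f$ is a polynomial with $\int\nabla f\rd\nu=0$, then $\Var_\nu f\le\frac12\int|\nabla f|^2\rd\nu$.
\end{lemma}

\begin{proof}
By approximation, correcting $f$ by a small linear function, we may replace $\nu$ by a probability measure $e^{-\Phi}\rd y$ on the whole space, with $\Phi$ smooth and $\nabla^2\Phi\ge I$. Let $L=\Delta-\nabla\Phi\cdot\nabla$. For $\varphi\in C_c^\infty$ put $\xi=\int\nabla\varphi\rd\nu$. Bochner's formula and the Poincar\'e inequality give
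$$\int(L\varphi)^2\rd\nu\ge\int\big(|\nabla\varphi|^2+|\nabla^2\varphi|^2\big)\rd\nu\ge2\int|\nabla\varphi-\xi|^2\rd\nu .$$
The functions $L\varphi$ are dense among the functions of mean zero in $L^2(\nu)$. Therefore
$$\Var_\nu f=\sup_\varphi\int\big(2\nabla f\cdot(\nabla\varphi-\xi)-(L\varphi)^2\big)\rd\nu\le\frac12\int|\nabla f|^2\rd\nu ,$$
as claimed.
\end{proof}

\begin{proposition}\label{concave}
The function $\log\mathcal Z$ is concave on $\R^E$.
\end{proposition}

\begin{proof}
As $N\to\infty$ along the powers of $2$, $k_t(x_0,x_N)$ is the decreasing limit of
$$\int_{\Omega^{N-1}}\prod_{j=1}^Ng_{t/N}(x_{j-1},x_j)\rd x_1\cdots\rd x_{N-1}.$$
The normalizing factors of the Gaussians contribute an affine function of $s$ to the logarithm. Concavity is preserved under pointwise limits. So it is enough to prove, for $\varepsilon>0$, the concavity of
$$s\longmapsto\log\int_{\Omega^M}\exp\Big(-\varepsilon|\mathbf x|^2-\sum_{e\in E}t_e^{-1}Q_e(\mathbf x)\Big)\rd\mathbf x,$$
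where the $Q_e$ are nonnegative $\Gamma$-invariant quadratic forms on $\R^{nM}$.

Fix $s$, and let $\nu$ be the probability measure defined by the integrand. Choose linear coordinates $y$ in which the exponent is $-|y|^2/2$. Then $t_e^{-1}Q_e=\frac12\,y\cdot M_ey$, with $M_e\ge0$ and $\sum M_e\le I$. The second derivative in the direction $a\in\R^E$ is
\begin{equation}\label{second}
\Var_\nu f-\frac12\int\sum_ea_e^2\,y\cdot M_ey\rd\nu,\qquad f(y)=\frac12\sum_ea_e\,y\cdot M_ey .
\end{equation}
The measure $\nu$ has barycentre $0$ and $\nabla f$ is linear, so $\int\nabla f\rd\nu=0$. For a unit vector $\xi$, the Cauchy--Schwarz inequality gives
$$(\xi\cdot\nabla f)^2\le\sum_e\xi\cdot M_e\xi\ \sum_ea_e^2\,y\cdot M_ey\le\sum_ea_e^2\,y\cdot M_ey .$$
By Lemma \ref{cfm}, the quantity \eqref{second} is nonpositive.
\end{proof}

\begin{lemma}\label{unif}
For every $\G$, $s$, $e\in E$ and $\theta\in(0,1)$,
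\begin{align}
\nu_s\{z_e\notin\theta\Omega^2\}&\le1-\theta^{2n},\label{u1}\\
\int|\nabla W_{t_e}(z_e)|\rd\nu_s&\le C(1+t_e^{-1/2}),\label{u2}\\
|D_e(s)+\lambda_1t_e|&\le C(1+t_e^{1/2}),\label{u3}\\
\int_{\{z_e\notin\theta\Omega^2\}}|J(s_e,z_e)|\rd\nu_s&\le C_L(1-\theta^{2n})\qquad\text{if }|s_e|\le L.\label{u4}
\end{align}
Here $C$ depends only on $\Omega$, and $C_L$ only on $\Omega$ and $L$.
\end{lemma}

\begin{proof}
Write $t=t_e$ and $W=W_t$. Let $m$ be the probability density of $z_e$ for the graph with the edge $e$ deleted. Under $\nu_s$, the density of $z_e$ is proportional to $k_tm$. Both $m$ and $k_t$ are log-concave and invariant, hence nonincreasing along rays. A probability density on $\Omega^2$ with this property gives mass at least $\theta^{2n}$ to $\theta\Omega^2$. This proves \eqref{u1}, and the same bound holds for $m$.

Next,
$$\int_{\Omega^2}k_t(\theta z)m(z)\rd z\le\int_{\Omega^2}k_t(\theta z)m(\theta z)\rd z\le\theta^{-2n}\int_{\Omega^2}k_tm\rd z .$$
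By Jensen's inequality, $\int(W(z_e)-W(\theta z_e))\rd\nu_s\le2n\log(1/\theta)$. Letting $\theta\to1$ and using Fatou's lemma, we get $\int z_e\cdot\nabla W(z_e)\rd\nu_s\le2n$. Take $r=r_0\min\{1,\sqrt t\}$ with $r_0=r_0(\Omega)$ small. By convexity and Lemma \ref{heat}(a),
$$r|\nabla W(z)|\le z\cdot\nabla W(z)+\sup_{|z'|\le r}W(z')-W(z)\le z\cdot\nabla W(z)+C.$$
This proves \eqref{u2}.

The function $\zeta(\sigma)=\log\int k_{e^\sigma}m\rd z$ is concave by Proposition \ref{concave}, and $D_e(s)=\zeta'(s_e)$. We bound it above by Lemma \ref{heat}(a). We bound it below by integrating only over $\theta\Omega^2$, with $\theta=\frac12\min\{1,e^{\sigma/2}\}$. The result is
\begin{equation}\label{zeta}
|\zeta(\sigma)|\le C(1+|\sigma|)\quad(\sigma\le0),\qquad|\zeta(\sigma)+\lambda_1e^\sigma|\le C\quad(\sigma\ge0).
\end{equation}
For $\sigma\ge1$, the derivative $\zeta'(\sigma)$ lies between the difference quotients with steps $\pm e^{-\sigma/2}$. Hence $|\zeta'(\sigma)+\lambda_1e^\sigma|\le Ce^{\sigma/2}$. For $\sigma\le1$ we have $-C\le\zeta'(1)\le\zeta'(\sigma)\le\zeta'(-\infty)\le C$. This proves \eqref{u3}.

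Finally, the left side of \eqref{u4} equals $\exp(-\zeta(s_e))\int_{\Omega^2\setminus\theta\Omega^2}t|\pa_tk_t|\,m\rd z$. So \eqref{u4} follows from \eqref{zeta} and Lemma \ref{heat}(a).
\end{proof}

\section{Uniqueness in centred convex domains}

System \eqref{LE} is \eqref{gen} with $\ell=1$, $F(v)=v^{p+1}/(p+1)$ and $G(u)=u^{q+1}/(q+1)$. In this case the shape of the tree of a solution is not random. It is the tree $\mathbb T$ whose black vertices have degree $q+1$ and whose white vertices have degree $p+1$. The environment reduces to the field $s=(s_e)$, where $s_e=\log t_e$.

Let $(s,\mathbf x)$ be the tree of a solution. By \eqref{root}, the time $t_o$ has a density bounded by $Ce^{-\lambda_1t}$. Thus
\begin{equation}\label{moment}
\E\,\Psi(s_o)<\infty,\qquad\text{where }\Psi(\sigma)=e^{-\sigma/2}+e^{4\sigma}.
\end{equation}
By Lemma \ref{heat}(c), $J(s_o,z_o)$ is integrable. We put
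$$D=\E\big[J(s_o,z_o)\mid s\big].$$

\subsection{From finite graphs to the tree}

Let $\G$ be a finite bipartite graph with the degrees of $\mathbb T$, with cyclic orders and marks. Choose a root edge uniformly, and lift the marks to the universal cover of its component. This gives a stationary marking of $\mathbb T$. We say that graphs $\G_j$ \emph{converge} to a stationary marking if their girth tends to infinity and these lifts converge to it in law. We write $\langle\cdot\rangle_j$ for the average over the edges of $\G_j$.

The next lemma is a case of the known fact that stationary marked trees are limits of finite graphs \cite{Bo,EL,BLS}. We include the short construction.

\begin{lemma}\label{sofic}
Let $\omega$ be a stationary marking of the edges of $\mathbb T$ by points of $\R^d$. Let $\Theta\ge0$ be continuous on $\R^d$, with $\E\,\Theta(\omega_o)<\infty$. Then there are finite marked graphs $(\G_j,\omega^j)$ converging to $\omega$ with $\sup_j\langle\Theta(\omega^j_e)\rangle_j<\infty$.
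\end{lemma}

\begin{proof}
Round the marks to a fine grid inside a large cube, and replace them by $0$ outside it. If the grid is fine enough, this increases $\E\,\Theta$ by at most $1+\Theta(0)$. By a diagonal argument we may therefore assume that the marks take finitely many values.

Fix $R$. Let $\mathcal W_R$ be the set of products of at most $R$ factors, each of which is a power of $\rho_-$ or of $\rho_+$. The \emph{type} of an edge $e$ is the function $\tau_e(w)=\omega_{we}$, $w\in\mathcal W_R$. For a single factor $\rho$,
\begin{equation}\label{type}
\tau_{\rho e}(w)=\tau_e(w\rho),\qquad w\in\mathcal W_{R-1}.
\end{equation}
Let $\alpha_\pm$ be the law of the ordered list of types around $o^\pm$. These two probability vectors are invariant under cyclic shifts and have the same one-dimensional marginals. The conditions are linear with rational coefficients. So we can approximate $\alpha_\pm$ by rational vectors that satisfy them and have the same supports. We keep the notation $\alpha_\pm$ for these.

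Take a suitably divisible integer $M$. For each list $\boldsymbol\tau$, take $M\alpha_-(\boldsymbol\tau)/(q+1)$ black vertices whose half-edges have the types $\boldsymbol\tau$. Do the same for white vertices, using $\alpha_+$ and $p+1$. Every type occurs equally often on the two sides, so we can join half-edges of equal type. Give each edge the mark that its type assigns to the empty word.

Relation \eqref{type} holds in the resulting graph. By induction on the length of $w\in\mathcal W_R$, the mark of $we$ is $\tau_e(w)$. So the marks within distance $R$ of a uniform edge have nearly the required law. Since free groups are residually finite, the graph has finite covers of arbitrarily large girth, and passing to a cover does not change this law. Now let $R\to\infty$.
\end{proof}

\begin{lemma}\label{limit}
Let $(s,\mathbf x)$ be the tree of a solution. Then almost surely
\begin{equation}\label{Dbound}
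|D+\lambda_1t_o|\le C(1+t_o^{1/2}).
\end{equation}
Let $\kappa=(\kappa_e)$ be further real marks such that $(s,\kappa)$ is stationary. If $(\G_j,s^j,\kappa^j)$ converges to $(s,\kappa)$ and $\langle\Psi(s^j_e)+|\kappa^j_e|^2\rangle_j$ is bounded, then
\begin{equation}\label{Dconv}
\langle\kappa^j_e\,D_e(s^j)\rangle_j\longrightarrow\E[\kappa_oD].
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{sofic} and \eqref{moment}, such graphs exist when $\kappa=0$. So we can prove both statements together.

Put points with law $\nu_{s^j}$ on $\G_j$, and lift them with the other marks. The lifts are tight by \eqref{u1}. Every limit point is admissible, with environment $(s,\kappa)$. Indeed, stationarity passes to the limit. Property (ii) says that resampling the points in $\Lambda$ preserves the expectation of each bounded continuous function of finitely many marks. This holds on $\G_j$ once the girth is large, and resampling maps such functions to functions of the same kind. Property (iii) follows from \eqref{u2} and Fatou's lemma.

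Another admissible pair with the same environment is obtained by drawing $\mathbf x$ from its conditional law given $s$, independently of $\kappa$. By Proposition \ref{points}, the lifts converge in law to this pair.

Let $\psi$ be a bounded continuous function of finitely many of the marks $s_e,\kappa_e$, and suppose that it vanishes when $|s_o|$ is large. The function $J$ is continuous, and \eqref{u4} controls it near $\pa(\Omega^2)$. Hence
$$\langle\psi_e\,D_e(s^j)\rangle_j\longrightarrow\E[\psi_oJ(s_o,z_o)]=\E[\psi_oD].$$
Taking $\psi\ge0$ and using \eqref{u3} gives \eqref{Dbound}. By \eqref{u3} and Young's inequality, $\langle|\kappa^j_eD_e(s^j)|^{4/3}\rangle_j$ is bounded. So \eqref{Dconv} follows by truncating in $s_o$ and $\kappa_o$.
\end{proof}

\subsection{The law of the times}

Let $(u,v)$ and $(\wt u,\wt v)$ be two solutions of \eqref{LE}. Denote their trees by $(s,\mathbf x)$ and $(\wt s,\wt{\mathbf x})$, and let $D=D(s)$ and $\wt D=\wt D(\wt s)$ be as above. Let $\mathcal C$ be the set of stationary couplings of $s$ and $\wt s$. It contains the product coupling, and it is convex and weakly compact.

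The next lemma is the case of equality in the monotonicity of $\nabla\log\mathcal Z$.

\begin{lemma}\label{equal}
If a coupling in $\mathcal C$ satisfies $\E[(s_o-\wt s_o)(D-\wt D)]=0$, then
$$\E[D\mid s_o,\wt s_o]=\E[\wt D\mid s_o,\wt s_o].$$
\end{lemma}

\begin{proof}
By Lemma \ref{sofic}, choose $(\G_j,s^j,\wt s^{\,j})$ converging to $(s,\wt s)$, with $\langle\Psi(s^j_e)+\Psi(\wt s^{\,j}_e)\rangle_j$ bounded. Apply Lemma \ref{limit} to each of the two solutions, with $\kappa=s-\wt s$. It gives
$$\eta_j:=\big\langle(s^j_e-\wt s^{\,j}_e)\big(D_e(\wt s^{\,j})-D_e(s^j)\big)\big\rangle_j\longrightarrow0 .$$
Choose positive $\varepsilon_j\to0$ with $\eta_j/\varepsilon_j\to0$. Let $\psi$ be bounded and continuous on $\R^2$. Put $\kappa^j_e=\psi(s^j_e,\wt s^{\,j}_e)$ and $\hat s^j=s^j+\varepsilon_j\kappa^j$.

By Proposition \ref{concave}, for all $\sigma,\sigma'\in\R^E$,
$$\log\mathcal Z(\sigma')\le\log\mathcal Z(\sigma)+\sum_eD_e(\sigma)(\sigma'_e-\sigma_e).$$
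Add these inequalities for $(\sigma,\sigma')=(s^j,\wt s^{\,j})$, $(\wt s^{\,j},\hat s^j)$ and $(\hat s^j,s^j)$. We obtain
$$0\le\eta_j+\varepsilon_j\big\langle\kappa^j_e\big(D_e(\wt s^{\,j})-D_e(\hat s^j)\big)\big\rangle_j .$$
The marks $(\hat s^j,\kappa^j)$ have the same limit as $(s^j,\kappa^j)$. Dividing by $\varepsilon_j$ and using Lemma \ref{limit} again, we find $\E[\psi(s_o,\wt s_o)(\wt D-D)]\ge0$. The same holds for $-\psi$.
\end{proof}

For $\varphi\in C_b^3(\R^2)$ define the random variable
$$\mathcal L\varphi=(\pa_1+\pa_2)^2\varphi+(1+D)\,\pa_1\varphi+(1+\wt D)\,\pa_2\varphi,$$
where the derivatives are taken at $(s_o,\wt s_o)$.

\begin{lemma}\label{stat}
There is a coupling in $\mathcal C$ for which $\E\,\mathcal L\varphi=0$ for all $\varphi\in C_b^3(\R^2)$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We show that for each $\varphi$ some coupling satisfies $\E\,\mathcal L\varphi\ge0$.

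Take a coupling in $\mathcal C$ that minimizes $\E\,\varphi(s_o,\wt s_o)$. Given $(s,\wt s)$, draw $\mathbf x$ and $\wt{\mathbf x}$ independently, from their conditional laws given $s$ and $\wt s$ respectively. By \eqref{density}, the variables $s_e$ are independent given $\mathbf x$, with densities proportional to $\sigma\mapsto e^\sigma k_{e^\sigma}(z_e)$. The same is true of the $\wt s_e$ given $\wt{\mathbf x}$.

Perform a Metropolis step with these densities on every edge. Use independent noises on different edges, and the same noise for $s_e$ and $\wt s_e$. The new fields again form a coupling in $\mathcal C$, so $\E\,\varphi$ cannot decrease. Here $\beta=1+J(s_o,z_o)$ is integrable, and therefore the densities lie in $W^{1,1}(\R)$ almost surely. Moreover $\E[\beta\mid s,\wt s]=1+D$, and likewise for $\wt\beta$. Lemma \ref{metro} gives $\E\,\mathcal L\varphi\ge0$.

{\bf Step 2.} The map $\Pi\mapsto\E_\Pi\mathcal L\varphi$ is affine on $\mathcal C$. It is also continuous. Indeed, $D$ and $\wt D$ can be approximated in $L^1$ by bounded continuous functions of $s$ and of $\wt s$, and the errors do not depend on $\Pi$.

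For $\varphi_1,\dots,\varphi_m$, the set of vectors $(\E_\Pi\mathcal L\varphi_i)_{i\le m}$, $\Pi\in\mathcal C$, is thus compact and convex. If it did not contain $0$, some linear combination $\varphi$ would satisfy $\E_\Pi\mathcal L\varphi<0$ for every $\Pi$. This contradicts Step 1. So the closed sets $\{\Pi:\E_\Pi\mathcal L\varphi=0\}$ have the finite intersection property, and $\mathcal C$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take the coupling of Lemma \ref{stat}, and put $a=s_o-\wt s_o$. With $\varphi(\sigma,\wt\sigma)=-Me^{-(\sigma-\wt\sigma)^2/2M}$ we get
$$\E\big[a\,e^{-a^2/2M}(D-\wt D)\big]=0 .$$
By \eqref{moment} and \eqref{Dbound} we may let $M\to\infty$. Lemma \ref{equal} then shows that $D$ and $\wt D$ have the same conditional expectation $\bar D$ given $(s_o,\wt s_o)$. The bound \eqref{Dbound} for the two solutions yields
$$\lambda_1|t_o-\wt t_o|\le C\big(2+t_o^{1/2}+\wt t_o^{\,1/2}\big)\qquad\text{almost surely}.$$

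Fix $\delta>0$. On the event $\{|a|\ge\delta\}$, this inequality forces $s_o\le L$ for some constant $L=L(\delta)$. By \eqref{Dbound}, there is then a constant $K$ with $|1+\bar D|\le K-1$ on this event.

Choose $\psi\in C_b^3(\R)$ that vanishes on $[-\delta,\delta]$ and is positive elsewhere. Choose $\chi\in C_b^3(\R)$ with $\chi(\sigma)=e^{K\sigma}$ for $\sigma\le L+1$. Let $\varphi(\sigma,\wt\sigma)=\psi(\sigma-\wt\sigma)\chi(\sigma)$. After conditioning on $(s_o,\wt s_o)$, the terms containing $\psi'$ cancel, and
$$0=\E\,\mathcal L\varphi=\E\big[\psi(a)\,Ke^{Ks_o}(K+1+\bar D)\big]\ge K\,\E\big[\psi(a)e^{Ks_o}\big].$$
Hence $|a|\le\delta$ almost surely. Since $\delta$ is arbitrary and the coupling is stationary, $s=\wt s$.

So the two environments have the same law. By Proposition \ref{points}, $(s,\mathbf x)$ and $(\wt s,\wt{\mathbf x})$ have the same law. By \eqref{root} and \eqref{green}, the points $x_{o^-}$ and $x_{o^+}$ have densities proportional to $u^{q+1}$ and $v^{p+1}$. Therefore $\wt u=c_1u$ and $\wt v=c_2v$ for some positive constants $c_1,c_2$. The equations give $c_1=c_2^p$ and $c_2=c_1^q$. Since $pq>1$, we conclude that $c_1=c_2=1$.
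\end{proof}

\begin{remark}
Theorem \ref{thm1} also holds for the system $(-\Delta)^mu=v^p$, $(-\Delta)^mv=u^q$ with Navier conditions, for every integer $m\ge1$. The measure $\rd t$ in \eqref{green} and in the construction of the tree becomes $t^{m-1}\rd t/(m-1)!$. The coefficients $1+D$ and $1+\wt D$ in $\mathcal L$ become $m+D$ and $m+\wt D$. The rest of the proof is unchanged.
\end{remark}

\end{document}
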